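\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ort}{Ort}

\begin{document}

\title[Counting closed geodesics by self-intersections]{Counting closed geodesics by self-intersections on cusped hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37D40. Secondary: 30F35, 53C22, 60F05}
\keywords{closed geodesics, self-intersections, cusps, limit laws}

\begin{abstract}
We study the distribution of the self-intersection number among the closed geodesics of length at most $L$ on a finite type hyperbolic surface with cusps. We find the limit law on every such surface of infinite area. It has two phase transitions in the critical exponent $\delta$: the typical self-intersection number is quadratic in $L$ only for $\delta>3/4$, and its fluctuations are Gaussian only for $\delta\ge5/6$. We also count the geodesics with exactly $k$ self-intersections. We do this in the typical range when $\delta<5/6$, and on every cusped surface for all $k$ well above the typical value, up to the extremal range described by Vo.
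\end{abstract}

\maketitle

\section{Introduction}

Let $X=\Gamma\backslash\HH$ be a complete orientable hyperbolic surface of finite type, with non-abelian fundamental group and at least one cusp. Funnels are allowed. Denote by $N(L,k)$ the number of primitive unoriented closed geodesics $\gamma$ on $X$ with length $\ell(\gamma)\le L$ and self-intersection number $i(\gamma,\gamma)=k$. We ask how this number depends on $k$ when $L$ is large.

For fixed $k$, it grows polynomially in $L$ by the work of Mirzakhani and its extensions (see \cite{ES}). Sapir \cite{Sa} and Parlier \cite{Pa} gave bounds in which $k$ may grow with $L$. Cusps are known to matter at the opposite extreme. Basmajian \cite{Ba} showed that a cusp allows $k$ self-intersections within length $2\log k+O(1)$. After work of Erlandsson and Parlier \cite{EP}, Vo \cite{Vo} proved that for large $k$ the shortest geodesics with at least $k$ self-intersections have exactly $k$, and obtain them by winding around a single cusp. One may ask whether the cusps govern only the shortest geodesics, or most of them.

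On a compact surface, Lalley \cite{La} proved that most geodesics of length at most $L$ have about $\kappa L^2$ self-intersections, and he found the order of the fluctuations. Chas and Lalley \cite{CL} proved a Gaussian law for curves sampled by word length. For cusped surfaces of finite area, Torkaman \cite{To} showed that the intersection points of closed geodesics equidistribute. Stable laws for the total winding around a cusp, which is an additive quantity, are due to Enriquez, Franchi and Le Jan \cite{EFL} and to Babillot and Peign\'e \cite{BP}.

Our answer depends on the critical exponent $\delta$ of $\Gamma$. Recall that $1/2<\delta\le1$, with $\delta=1$ exactly when the area is finite, and that the number of closed geodesics of length at most $L$ satisfies
\begin{equation}\label{pgt}
\pi(L)\sim \frac{e^{\delta L}}{2\delta L}
\end{equation}
(see \cite{Su,Ro}). Put $\alpha=2\delta-1$. Each cusp $c$ has a constant $\lambda_c>0$, defined in Lemma \ref{tails}: a generic geodesic makes about $\lambda_cu^{-\alpha}$ excursions per unit length that wind more than $u$ times around $c$. Let $\Pi_c$ be independent Poisson counting processes of rate one. For $\alpha<2/3$, set
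\begin{equation}\label{defQ}
Q=\sum_{\text{cusps }c}\int_0^\infty\Big(\Pi_c(\lambda_ct^{-\alpha})^2-\lambda_c^2t^{-2\alpha}\chi(t)\Big)\,dt,
\end{equation}
where $\chi=0$ if $\alpha<1/2$, $\chi=\mathbf 1_{(0,1)}$ if $\alpha=1/2$, and $\chi=1$ if $\alpha>1/2$. The integral converges almost surely, because $\EE|\Pi_c(s)^2-s^2|\le s+2s^{3/2}$. The law of $Q$ has a heavy tail (Lemma \ref{density}), so it is not Gaussian.

\begin{theorem}\label{T1}
Suppose that $X$ has infinite area. Let $\gamma_L$ be chosen uniformly among the closed geodesics of length at most $L$. Then
\[
\frac{i(\gamma_L,\gamma_L)-m(L)}{b(L)}
\]
converges in distribution as $L\to\infty$, according to the following table.
\[
\begin{array}{c|c|c|c}
 & m(L) & b(L) & \text{limit}\\ \hline
1/2<\delta<3/4 & 0 & L^{1/\alpha} & Q\\
\delta=3/4 & 2\big(\sum\lambda_c^2\big)L^2\log L+\kappa'L^2 & L^{2} & Q\\
3/4<\delta<5/6 & \kappa L^2 & L^{1/\alpha} & Q\\
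\delta=5/6 & \kappa L^2 & L^{3/2}\sqrt{\log L} & \mathcal N\big(0,36\sum\lambda_c^3\big)\\
5/6<\delta<1 & \kappa L^2 & L^{3/2} & \mathcal N(0,\sigma^2)
\end{array}
\]
The constants $\kappa>0$, $\sigma>0$ and $\kappa'\in\mathbb R$ depend only on $X$.
\end{theorem}

Thus Lalley's quadratic law fails for $\delta\le3/4$. A fixed compact set contains only $O(L^2)$ self-intersections \cite{EP}, so in this range a typical geodesic makes almost all of its self-intersections in the cusps, as the shortest ones do.

In the first three cases, we can prescribe the self-intersection number exactly.

\begin{theorem}\label{T2}
If $\delta<5/6$, then $Q$ has a continuous density $f$, and uniformly in $k$,
\[
N(L,k)=\frac{\pi(L)}{b(L)}\left(f\Big(\frac{k-m(L)}{b(L)}\Big)+o(1)\right).
\]
\end{theorem}

The next result covers larger $k$, and holds in finite area too. Let $K(L)$ be $L^{1/\alpha}$, $L^2\log L$ or $L^2$, according as $\delta$ is smaller than, equal to or larger than $3/4$. Let $\Ort(t)$ be the number of oriented orthogeodesics of length at most $t$ from the length one horocycle of a cusp to the same horocycle, summed over the cusps. By \cite{PP}, $\Ort(t)\sim\rho e^{\delta t}$ for some $\rho>0$. For a surface of finite area with $n$ cusps, $\rho=n/(\pi\operatorname{area}(X))$.

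\begin{theorem}\label{T3}
For every $\eps>0$ there is a constant $A=A(X,\eps)$ such that, if $L\ge2$, $k\ge A\,K(L)$ and $t=L-2\log k$, then
\[
\Ort(t-\eps)-\eps e^{\delta t}\le N(L,k)\le \Ort(t+\eps)+\eps e^{\delta t}.
\]
\end{theorem}

The geodesics in Vo's theorem correspond to the first jump of $\Ort$. We obtain the following asymptotic formulas.

\begin{corollary}\label{C}
\begin{enumerate}
\item If $t$ is not a jump point of $\Ort$, then $N(2\log k+t,k)=\Ort(t)$ for all large $k$.
\item If $k/K(L)\to\infty$ and $k=o(e^{L/2})$, then $N(L,k)\sim\rho\, e^{\delta L}k^{-2\delta}$.
\item If $\delta<3/4$ and $\eps>0$, then for $\eps L^{1/\alpha}\le k=o(e^{L/2})$ we have
\[
N(L,k)\sim\pi(L)\,L^{-1/\alpha}f(kL^{-1/\alpha}).
\]
\end{enumerate}
\end{corollary}

Following \cite{La,CL}, we write the self-intersection number as a double sum along a symbolic orbit and use Hoeffding's decomposition. We count crossings through common segments in a tree, as in \cite{CoL}, and our coding is a version of the cutting sequences of \cite{Se}. The main point is that the double sum splits into an explicit quadratic form in the winding numbers and a sum of bounded terms. To pass to closed geodesics we combine Margulis' flow boxes with an argument of Gou\"ezel \cite{Go}. The exact counts use the insertion of loops around a cusp, which comes from \cite{Ba,EP,Vo}.

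Section \ref{S2} sets up the coding and the splitting. Theorem \ref{T1} is proved in Section \ref{S3}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S4}. Section \ref{S5} contains the proof of the corollary and some remarks.

\section{Preliminary computations}\label{S2}

The constants $C>1$ and $\theta\in(0,1)$ depend only on $X$ and may change from line to line. We write $O_P$ and $o_P$ for estimates in probability. Self-intersections are counted with multiplicity. For a primitive closed geodesic, their number is the least number of double points of a generic curve in its homotopy class.

\medskip\noindent\textit{Runs and letters.}
Cut $X$ into triangles along disjoint simple complete geodesics that join ends to ends and are orthogonal to the boundary of the convex core. Lift this to $\HH$. We call the lifted geodesics \emph{edges} and the lifted ends \emph{poles}. The dual graph is a trivalent tree. The triangles with a corner at a pole $P$ form a line in the tree, the \emph{fan} of $P$. If $P$ lies over the end $c$, its stabilizer is infinite cyclic, and a generator shifts the fan by some number $d_c$ of triangles.

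An oriented geodesic of $\HH$ is \emph{regular} if its endpoints are limit points not fixed by the stabilizer of any pole. Lifts of closed geodesics are regular, except for the finitely many boundary curves of the convex core, which we ignore. A regular geodesic traces a line in the tree, and cuts off one corner in each triangle that it crosses. A \emph{run} is a maximal string of consecutive triangles in which it cuts off the same pole. This pole is the \emph{pivot} of the run. The \emph{winding} $w$ of the run is its number of triangles divided by $d_c$. Runs are finite, and their pivots lie alternately on the left and on the right.

Two consecutive runs meet at a \emph{switch}. There the geodesic crosses a quadrilateral made of two triangles, from a side $e^-$ to the opposite side $e^+$. These sides have no pole in common, and there are finitely many switches modulo $\Gamma$. Hence $d(e^-,e^+)\ge d_0$ for some $d_0>0$. Let $o$ be the midpoint of the common perpendicular of $e^-$ and $e^+$. In the disc model centred at $o$, the backward and forward endpoints $\xi,\eta$ lie in the arcs $A^-,A^+$ cut off by $e^-,e^+$, which are a definite distance apart.

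A \emph{letter} is the $\Gamma$-orbit of a left run followed by a right run, together with the switches at its two extremities. Let $\Sigma$ be the set of sequences $x=(x_j)_{j\in\mathbb Z}$ of letters in which each letter begins where the previous one ends, and let $T$ be the shift. Since $\Gamma$ acts freely on edges, $\Sigma$ is the set of $\Gamma$-orbits of regular geodesics with a distinguished letter. A run can have any positive number of triangles, so every edge path in the triangulation of $X$ occurs as a sequence of pivots. The graph of this triangulation is connected and has closed paths of length three. Therefore $T$ is topologically mixing.

A \emph{$q$-cylinder} is a subset of $\Sigma$ on which $x_{-q},\dots,x_q$ are prescribed. A function on $\Sigma$ is \emph{H\"older} if it is bounded and varies by at most $C\theta^q$ on each $q$-cylinder. Prescribing $q$ letters on one side of a switch confines the corresponding endpoint to an arc of diameter at most $C\theta^q$, since this arc is cut off by an edge at distance at least $qd_0$ from $o$.

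At the initial switch of $x_j$, \emph{mark} the point $z_j$ where the geodesic crosses the perpendicular bisector of the common perpendicular. Put $r(x)=d(z_0,z_1)\ge d_0$. The mark depends smoothly on $(\xi,\eta)\in A^-\times A^+$, so
\[
r(x)=r^0(x_0)+r^1(x),
\]
where $r^1$ is H\"older and $r^0$ is the distance between the points $o$ at the two extremities of $x_0$. We write $S_M\varphi=\sum_{0\le j<M}\varphi\circ T^j$.

\medskip\noindent\textit{The measure.}
Let $\nu$ be the Patterson--Sullivan measure. It is $\delta$-conformal, it has no atoms, and its support is the limit set. The $\Gamma$-invariant measure
\begin{equation}\label{bms}
|\xi-\eta|^{-2\delta}\,d\nu(\xi)\,d\nu(\eta)
\end{equation}
on oriented geodesics induces a finite measure on $T^1X$, for which the geodesic flow $\phi_t$ is mixing \cite{Su,Ro}. Normalize it to a probability $\mu$. The marks form a cross-section, so $(T^1X,\phi_t,\mu)$ is the suspension of $(\Sigma,T,\PP)$ with roof $r$, for a $T$-invariant probability $\PP$. Seen from a switch, $\PP$ is a fixed multiple of \eqref{bms} on $A^-\times A^+$. Put $\bar r=\EE r$.

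\begin{lemma}\label{mixing}
\begin{enumerate}
\item If the event $\mathcal A$ depends on the runs of index less than $j$, and $\mathcal B$ on those of index at least $j$, then $\PP(\mathcal A\cap\mathcal B)\le C\,\PP(\mathcal A)\PP(\mathcal B)$.
\item If $\mathcal A$ depends on the letters of index at most $0$, and $\mathcal B$ on those of index at least $j\ge1$, then
$|\PP(\mathcal A\cap\mathcal B)-\PP(\mathcal A)\PP(\mathcal B)|\le C\theta^j\,\PP(\mathcal A)\PP(\mathcal B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the switch, the past is a function of $\xi$ and the future is a function of $\eta$. The density in \eqref{bms} is bounded above and below on $A^-\times A^+$, and there are finitely many switches. This gives (1).

The conditional law of $\eta$ given $\xi$ is proportional to $|\xi-\eta|^{-2\delta}d\nu(\eta)$. So $\log\PP(x_0\mid x_{-1},x_{-2},\dots)$ changes by at most $C\theta^q$ when the letters before $x_{-q}$ are changed. Also, the letters have only finitely many different sets of predecessors. This says that the shift on pasts is a probability preserving Gibbs--Markov map. Such a map, when topologically mixing, is exponentially continued fraction mixing, which is (2); see \cite[\S1]{AD} and \cite[\S4.7]{Aa}.
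\end{proof}

Put $q_L=\lfloor\log^2L\rfloor$. We record two consequences of (2). First, any string of $q$ letters has probability at most $C\theta^q$. Second, divide $O(L)$ consecutive letters into \emph{blocks} of $q_L^2$ letters, separated by \emph{gaps} of $q_L$ letters. Then the joint law of the blocks is within $o(1)$, in total variation, of that of independent blocks.

For an end $c$, let $n_{c,u}(x_0)\in\{0,1,2\}$ be the number of runs of $x_0$ around $c$ with winding greater than $u$. Put $p_c(u)=\EE\,n_{c,u}$.

\begin{lemma}\label{tails}
For a cusp $c$, there is $\lambda_c>0$ such that $p_c(u)=\bar r\lambda_cu^{-\alpha}+O(u^{-\alpha-1})$ as $u\to\infty$. For a funnel, $p_c(u)\le C\theta^u$. Moreover, $r^0$ has an exponential moment.
\end{lemma}

\begin{proof}
For a cusp, use the upper half-plane with the pole at $\infty$ and its stabilizer generated by $\tau_c:z\mapsto z+1$. Then \eqref{bms} becomes $|\xi-\eta|^{-2\delta}d\nu_c(\xi)d\nu_c(\eta)$ for a $1$-periodic Radon measure $\nu_c$. The edges at $\infty$ are vertical, with $d_c$ of them per period. So every regular geodesic with $|\xi-\eta|>C$ has pivot $\infty$, and every geodesic with this pivot satisfies
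\begin{equation}\label{diam}
|\xi-\eta|\ge C^{-1}\qquad\text{and}\qquad\big|w-|\xi-\eta|\big|\le C.
\end{equation}
Integrating over $\xi\in[0,1)$ and $|\eta-\xi|>u+O(1)$ gives the first claim.

At a funnel the stabilizer is hyperbolic. By conformality, the $\nu$-measure of the arc of forward endpoints decays geometrically with the number of full turns.

Finally, by the triangle inequality, $r^0$ is at most $C$ plus a contribution from each of the two runs. This contribution is $2\log(1+w)$ at a cusp and $Cw$ at a funnel.
\end{proof}

A word $W=x_0\dots x_{M-1}$ is \emph{closed} if it ends at the switch where it begins. It then determines a periodic sequence $W^\infty$ and a hyperbolic element $\tau_W$, with translation length $\ell(W)=S_Mr(W^\infty)$. A primitive oriented closed geodesic with $M$ letters corresponds to $M$ closed words. Let $[W]$ be the set of sequences beginning with $W$. Let $[W]_q$ be the set of those that agree with $W^\infty$ at the indices $-q,\dots,M+q$.

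\begin{lemma}\label{words}
Let $W$ be closed, and let $D$ be the $q$-cylinder containing $W^\infty$.
\begin{enumerate}
\item We have $\PP([W]_q)=e^{O(\theta^q)}\PP(D)e^{-\delta\ell(W)}$, and $|S_Mr-\ell(W)|\le C\theta^q$ on $[W]_q$.
\item For any event $\mathcal A$, at most $Ce^{\delta t}\PP(\mathcal A)$ closed words satisfy $\ell(W)\le t$ and $[W]\subset\mathcal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The estimate on $S_Mr$ holds because $r^1$ is H\"older. Write $\tau=\tau_W$, and write $D$ as a product of arcs $D^-\times D^+$. Then $[W]_q=D^-\times\tau D^+$ and $\tau D^+\subset D^+$. If $\tau^-\in D^-$ is the repelling fixed point, then
\[
|\tau'(\eta)|=e^{-\ell(W)}\frac{|\tau\eta-\tau^-|^2}{|\eta-\tau^-|^2}=e^{-\ell(W)+O(\theta^q)}\qquad(\eta\in D^+).
\]
Conformality now gives (1).

With $A^\pm$ in place of $D^\pm$, the same argument gives $\PP([W])\ge C^{-1}e^{-\delta\ell(W)}$, and $|S_Mr-\ell(W)|\le C$ on $[W]$. Since $r\ge d_0$, a sequence lies in at most $C$ of the sets $[W]$ with $\ell(W)$ in a given unit interval. Summing over unit intervals gives (2).
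\end{proof}

We will use the Rademacher--Menshov inequality \cite{Mo}. If the increments of $U_0=0,U_1,\dots,U_n$ satisfy $\EE(U_{j'}-U_j)^2\le B|j'-j|$, then $\EE\max U_j^2\le Bn(\log_22n)^2$. Put
\[
M_0=\lfloor L/\bar r\rfloor,\qquad\mathcal M=\{M:|M-M_0|\le L^{2/3}\}.
\]

\begin{lemma}\label{sums}
Let $\varphi=\varphi^0(x_0)+\varphi^1(x)$ have mean zero, with $\varphi^0\in L^2$ and $\varphi^1$ H\"older. Then $|\EE(\varphi\cdot\varphi\circ T^j)|\le C_\varphi\theta^{|j|}$, and
\[
\EE(S_M\varphi)^2\le C_\varphi M,\qquad \EE\max_{M\in\mathcal M}(S_M\varphi-S_{M_0}\varphi)^2\le C_\varphi L^{2/3}\log^2L.
\]
If $\varphi^1=0$, one can take $C_\varphi=C\,\EE\varphi^2$.
\end{lemma}

\begin{proof}
For the first bound, replace $\varphi^1$ by its averages on $\lfloor |j|/3\rfloor$-cylinders and apply Lemma \ref{mixing}(2). The second follows from it, and the third from the Rademacher--Menshov inequality.
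\end{proof}

\noindent\textit{The self-intersection number.}
We use repeatedly that three pairwise intersecting subtrees of a tree have a common vertex.

Two regular geodesics $g,g'$ that cross have at least one common pivot, and only finitely many. Indeed, their lines share a finite segment containing at least one edge. In the last triangle of this segment, $g$ cuts off one endpoint $P$ of the last common edge, and $g'$ cuts off the other endpoint $P'$. If they did the same in the preceding triangle, they would separate there without crossing. So one of them changes its pivot, and $P$ or $P'$ is a common pivot. Finiteness holds because the fan of a common pivot meets the common segment.

Let $\omega(g,g')$ be the inverse of the number of common pivots if $g$ and $g'$ cross, and $0$ otherwise. For $x,y\in\Sigma$, represented by geodesics $g,g'$, define the symmetric kernel
\[
H(x,y)=\sum_{P,P'}\ \sum_{\tau\in\Gamma,\ \tau P'=P}\omega(g,\tau g'),
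\]
where $P$ ranges over the two pivots of $x_0$, and $P'$ over those of $y_0$. Put
\[
I_M(x)=\frac12\sum_{0\le j,j'<M}H(T^jx,T^{j'}x),\qquad
R(x,y)=H(x,y)-2\sum_c\int_0^\infty n_{c,u}(x_0)\,n_{c,u}(y_0)\,du.
\]
Sums over $c$ run over all ends unless stated otherwise. With $Y_c(u)=S_Mn_{c,u}$, we have
\begin{equation}\label{split}
I_M=\sum_c\int_0^\infty Y_c(u)^2\,du+\frac12\sum_{0\le j,j'<M}R(T^jx,T^{j'}x).
\end{equation}
Let $B_q$ be the union of the products of two $q$-cylinders on which $R$ is not constant.

\begin{lemma}\label{kernel}
\begin{enumerate}
\item If $W$ is a primitive closed word with $M$ letters and $\gamma$ is its geodesic, then $i(\gamma,\gamma)=I_M(W^\infty)$.
\item The function $R$ is bounded.
\item For every $x$, we have $\PP\{y:(x,y)\in B_q\}\le C\theta^q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g$ be the axis of $\tau_W$. Then $2i(\gamma,\gamma)$ is the number of $\langle\tau_W\rangle$-orbits of lifts of $\gamma$ that cross $g$. Share each such lift equally among its common pivots with $g$. The lifts with a given pivot $P$ correspond bijectively to the pairs $(P',\tau)$ with $\tau P'=P$, where $P'$ is a pivot in one period of $g$. This gives the formula.

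(2) Consider two runs around the same end, with windings $w,w'$. The elements $\tau$ form a coset of the stabilizer of $P$. A geodesic with pivot $P$ meets the fan of $P$ in its run and in one more triangle at each extremity. Call these two triangles its \emph{feet}. Its endpoints and its other pivots lie in the closed regions cut off by the sides of the feet opposite to $P$.

For all but boundedly many $\tau$, the four feet of $g$ and $\tau g'$ are pairwise distinct and non-adjacent. Then $P$ is the only common pivot, and the geodesics cross exactly when their feet alternate along the fan. The feet alternate for $2\min(w,w')+O(1)$ values of $\tau$. Since $\min(w,w')=\int_0^\infty\mathbf 1_{w>u}\mathbf 1_{w'>u}\,du$, the claim follows.

(3) Fix two $q$-cylinders with $q\ge5$, and fix $P,P',\tau$. The letters of index $-q,\dots,q$ determine finite segments of the lines of $g$ and $\tau g'$. Each line meets the fan of $P$ only within its letters of index $-1,0,1$.

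If the two segments are disjoint, then so are the lines, and $\omega(g,\tau g')=0$. Otherwise their intersection contains a triangle of the fan of $P$. Suppose that it avoids the letters of index $\pm q$ of both segments. Then it is the whole intersection of the lines. The crossing and the common pivots are determined by the turns made in its triangles and in their neighbours, so $\omega(g,\tau g')$ is again constant.

Hence, if $(x,y)\in B_q$, then for some $\tau$ the intersection contains $q-2$ complete letters of one segment. It follows that $q-4$ consecutive letters among $y_{-q},\dots,y_q$ can be read, in one direction or the other, in the segment of $x$. Given $x$, there are $O(q^2)$ choices for this string and its position. Each has probability at most $C\theta^q$.
\end{proof}

By (2) and (3), the function $h^1(x)=\int R(x,y)\,d\PP(y)$ is H\"older. Put $\bar R=\EE h^1$. Let $\mathcal E_L$ be the event that $(T^jx,T^{j'}x)\notin B_{q_L}$ whenever $0\le j,j'\le 2L/d_0$ and $|j-j'|>2q_L$. By Lemmas \ref{mixing}(1) and \ref{kernel}(3), $\PP(\mathcal E_L)\to1$.

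\begin{lemma}\label{remainder}
We have
\[
\max_{M\le 2L/d_0}\Big|\frac12\sum_{0\le j,j'<M}R(T^jx,T^{j'}x)-M\,S_Mh^1+\frac12M^2\bar R\Big|=O_P(L\log^3L).
\]
\end{lemma}

\begin{proof}
The expression inside the absolute value is half the double sum of $R^\circ(x,y)=R(x,y)-h^1(x)-h^1(y)+\bar R$. Write $q=q_L$, and let $G$ be the average of $R^\circ$ on products of $q$-cylinders. Outside $B_q$ we have $|R^\circ-G|\le C\theta^q$. So on $\mathcal E_L$, replacing $R^\circ$ by $G$ changes the double sum by $O(qL)$.

Let $U_M$ be the double sum of $G$. The function $G$ is bounded and has mean zero in each variable separately. By Lemma \ref{mixing}(2), the expectation of a product of two terms of $U_M$ is $O(\theta^q)$ if one of the four indices is at distance more than $3q$ from the other three. Only $O(q^2L(M'-M))$ quadruples have no such index and have an index in $[M,M')$. Hence $\EE(U_{M'}-U_M)^2\le Cq^2L(M'-M)$, and the Rademacher--Menshov inequality finishes the proof.
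\end{proof}

\section{The proof of Theorem \ref{T1}}\label{S3}

In this section $\delta<1$. We write $m=m(L)$ and $b=b(L)$, and $\Xi$ for the limit in the table. In all cases $b\ge L^{3/2}$, and changing $L$ by a bounded amount changes $m$ and $b$ by $o(b)$. We first treat random sequences.

\begin{proposition}\label{model}
Let $M=M(x)$ be the least integer with $S_Mr(x)\ge L$. Under $\PP$, the variable $(I_M-m)/b$ converges in distribution to $\Xi$.
\end{proposition}

\begin{proof}
By Lemma \ref{sums} and Chebyshev's inequality, $M=M_0+O_P(\sqrt L)$. In particular $M\in\mathcal M$ with probability tending to one. Since $r\in L^2$, we also have $S_Mr=L+o_P(\sqrt L)$. For $\alpha>1/2$, set
\[
\bar H=\iint H\,d\PP\,d\PP=2\sum_c\int_0^\infty p_c^2\,du+\bar R,\qquad\kappa=\frac{\bar H}{2\bar r^2}.
\]
These are finite by Lemma \ref{tails}. They are positive because $H\ge0$, and $H>0$ when both letters have long runs around the same cusp.

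\medskip\noindent\textit{The case $\alpha<2/3$.}
Here $b=L^{1/\alpha}$. By Lemmas \ref{sums} and \ref{remainder}, the second term in \eqref{split} is $\frac12\bar R(L/\bar r)^2+o_P(b)$. The first term increases with $M$, so it suffices to find its limit law for the two deterministic values $M=M_0\pm\lfloor\sqrt L\log L\rfloor$. For $0<v<1$, write
\begin{equation}\label{three}
\int_0^\infty Y_c^2\,du=M^2\int_0^{vb}p_c^2\,du+\int_0^{vb}(Y_c^2-M^2p_c^2)\,du+\int_{vb}^\infty Y_c^2\,du.
\end{equation}

By Lemma \ref{sums}, $Y_c(u)$ has variance at most $CLp_c(u)$. Hence $\EE|Y_c^2-M^2p_c^2|\le C(Lp_c+(Lp_c)^{3/2})$. Since $p_c(u)\le Cu^{-\alpha}$, the middle term in \eqref{three} has $L^1$ norm at most $Cb\,v^{1-3\alpha/2}$.

For the last term, consider the runs with winding greater than $vb$. By Lemma \ref{mixing}(1), the expected number of pairs of such runs in the same block tends to zero. So does the expected number of such runs in the gaps or around funnels. For a cusp, $Mp_c(tb)\to\lambda_ct^{-\alpha}$. As the blocks are asymptotically independent, the Poisson limit theorem shows that the points $w/b$ given by these runs converge to independent Poisson processes, one for each cusp. So the last terms, divided by $b$, converge jointly to $\int_v^\infty\Pi_c(\lambda_ct^{-\alpha})^2dt$.

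For a funnel, the first term is $(L/\bar r)^2\int_0^\infty p_c^2\,du+o(b)$. For a cusp, Lemma \ref{tails} shows that up to $o(b)$ it equals
\[
\begin{cases}
b\lambda_c^2\int_0^vt^{-2\alpha}dt&\text{if }\alpha<1/2,\\[2pt]
(2\lambda_c^2\log L+\text{const})L^2-b\lambda_c^2\int_v^1t^{-1}dt&\text{if }\alpha=1/2,\\[2pt]
(L/\bar r)^2\int_0^\infty p_c^2\,du-b\lambda_c^2\int_v^\infty t^{-2\alpha}dt&\text{if }\alpha>1/2.
\end{cases}
\]
The terms of order $L^2$ are $o(b)$ if $\alpha<1/2$. They define $\kappa'$ if $\alpha=1/2$, and they add up to $\kappa L^2$ if $\alpha>1/2$. Letting $L\to\infty$ and then $v\to0$ gives the limit \eqref{defQ}.

\medskip\noindent\textit{Reduction to a single sum when $\alpha\ge2/3$.}
Put
\[
h^0(x_0)=2\sum_c\int_0^\infty n_{c,u}(x_0)p_c(u)\,du,\qquad
\varphi=h^0+h^1-\frac{\bar H}{\bar r}\,r,\qquad
V=\sum_c\int_0^\infty(Y_c-Mp_c)^2du.
\]
The function $\varphi$ has mean zero. Expanding $V$ and using \eqref{split} and Lemma \ref{remainder}, we get
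\begin{align*}
I_M&=V+M\,S_M\varphi+\kappa\big((S_Mr)^2-(S_Mr-M\bar r)^2\big)+O_P(L\log^3L)\\
&=V+M\,S_M\varphi+\kappa L^2+o_P(L^{3/2}).
\end{align*}

We claim that $V=O_P(L^{1/\alpha})$. Let $U=AL^{1/\alpha}$ with $A\ge1$. With probability at least $1-CA^{-\alpha}$, no winding among the first $2M_0$ letters exceeds $U$. Then the range $u>U$ contributes at most $CL^2U^{1-2\alpha}\le CL^{1/\alpha}$ to $V$. By Lemma \ref{sums}, $\EE\max_{M\in\mathcal M}(Y_c-Mp_c)^2\le CLp_c$. So the contribution of $u\le U$, maximized over $M\in\mathcal M$, has mean at most $CLU^{1-\alpha}=CA^{1-\alpha}L^{1/\alpha}$. This proves the claim.

As $L^{1/\alpha}=o(b)$, it remains to study $M\,S_M\varphi$. By Lemma \ref{tails},
\begin{equation}\label{hzero}
h^0(x_0)=\sum_{\text{cusp runs of }x_0}\frac{2\bar r\lambda_c}{1-\alpha}\,w^{1-\alpha}+O(1).
\end{equation}

\noindent\textit{The case $\alpha>2/3$.}
Now $h^0\in L^2$, and by Lemma \ref{sums} we may replace $M$ by $M_0$. The variance of $S_{M_0}\varphi/\sqrt{M_0}$ tends to $\sigma_0^2=\sum_{j\in\mathbb Z}\EE(\varphi\cdot\varphi\circ T^j)$. The letters form an exponentially $\phi$-mixing sequence, and $\varphi$ is approximated exponentially well in $L^2$ by its averages on $q$-cylinders. If $\sigma_0>0$, the central limit theorem for such functions \cite[Theorem 21.1]{Bi} gives the result with $\sigma^2=\sigma_0^2/\bar r^3$.

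Suppose that $\sigma_0=0$, and fix a letter $a$. By the Cauchy--Schwarz inequality, the covariance of $S_M\varphi$ and $S_M\mathbf 1_{x_0=a}$ is $o(M)$ as $M\to\infty$. Therefore
\[
\sum_{j\in\mathbb Z}\EE(\varphi\circ T^j\mid x_0=a)=0.
\]
By Lemma \ref{mixing}(2), the terms with $j\ne0$ are $O(\theta^{|j|})$, uniformly in $a$. The term $j=0$ is $h^0(a)-(\bar H/\bar r)r^0(a)+O(1)$. Let one run of $a$ wind $w\to\infty$ times around a cusp, and keep the other run bounded. Then $h^0(a)$ grows like $w^{1-\alpha}$ while $r^0(a)=O(\log w)$. This is a contradiction, so $\sigma_0>0$.

\medskip\noindent\textit{The case $\alpha=2/3$.}
By \eqref{hzero}, $\varphi$ is the sum of $6\bar r\lambda_cw^{1/3}$ over the cusp runs of $x_0$, plus a fixed function covered by Lemma \ref{sums}. After centring, the latter contributes $O_P(\sqrt L)$ to $S_M\varphi$. Split the former according to the size of $w$, and centre each part. Put $u_1=L^{3/2}/\log^{15}L$.

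The runs with $w>L^{3/2}$ contribute $O(\sqrt L)$ in $L^1$. The part with $u_1<w\le L^{3/2}$ has second moment $O(\log\log L)$ per letter, so by Lemma \ref{sums} it contributes $o_P(\sqrt{L\log L})$.

The part with $w\le u_1$ has bounded mean. By Lemmas \ref{tails} and \ref{mixing}(1), its second moment is asymptotic to
\[
\sum_{\text{cusps}}36\bar r^2\lambda_c^2\cdot\tfrac23\bar r\lambda_c\log u_1\sim B\log L,\qquad B=36\bar r^3\sum_{\text{cusps}}\lambda_c^3.
\]
By Lemma \ref{mixing}(2), its covariances at distance $j\ge1$ are $O(\theta^j)$. So we may replace $M$ by $M_0$ and discard the gaps. The sum over a block has variance asymptotic to $q_L^2B\log L$, and is bounded by $Cq_L^2u_1^{1/3}=o(\sqrt L)$. Lindeberg's theorem shows that $S_M\varphi/\sqrt{M_0B\log L}$ is asymptotically standard normal. Since $M_0^3B\sim36L^3\sum\lambda_c^3$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
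For $v\in T^1X$, let $x$ be its coding, starting at the first mark at a time $\ge0$, and let $M$ be the number of marks in the time interval $[0,L)$. Fix a Lipschitz function $\Psi:\mathbb R\to[0,1]$, and put
\[
G_L(v)=\Psi\big((I_M(x)-m)/b\big).
\]
Adding or removing a letter with windings at most $w$ changes $I_M$ by at most $CL(1+w)$. Since $\mu$ is invariant and $L=o(b)$, it follows that $G_L\circ\phi_s-G_L\to0$ in $L^1(\mu)$ for each fixed $s$.

\medskip\noindent\textit{Conditioning on both extremities.}
We claim that for bounded functions $\Phi_1,\Phi_2$,
\begin{equation}\label{both}
\int\Phi_1\cdot G_L\cdot\Phi_2\circ\phi_L\,d\mu\longrightarrow\mu(\Phi_1)\mu(\Phi_2)\,\EE\Psi(\Xi).
\end{equation}
We argue as in \cite{Go}. For fixed $S$, the left side is $\int G_LZ\,d\mu+o(1)$, where
\[
Z=\frac1S\int_0^S\Phi_1\circ\phi_s\cdot\Phi_2\circ\phi_{L+s}\,ds.
\]
By mixing, as $L\to\infty$, the mean of $Z$ tends to $\mu(\Phi_1)\mu(\Phi_2)$, and the mean of $Z^2$ tends to
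\[
\frac1{S^2}\int_0^S\!\!\int_0^S\mu(\Phi_1\cdot\Phi_1\circ\phi_{s-s'})\,\mu(\Phi_2\cdot\Phi_2\circ\phi_{s-s'})\,ds\,ds'.
\]
This tends to $\mu(\Phi_1)^2\mu(\Phi_2)^2$ as $S\to\infty$. So the left side of \eqref{both} is $\mu(\Phi_1)\mu(\Phi_2)\mu(G_L)+o(1)$. Now take $\Phi_2=1$, and let $\Phi_1$ be the indicator of $\{\phi_{-s}x:x\in\Sigma,\ 0<s<d_0\}$. Proposition \ref{model} then shows that $\mu(G_L)\to\EE\Psi(\Xi)$, which proves \eqref{both}.

Let $D$ be a $q$-cylinder and let $0<\eps<d_0$. Apply \eqref{both} with $\Phi_1=\Phi_2$ the indicator of $\{\phi_{-s}x:x\in D,\ 0<s<\eps\}$. For $\Theta(s)=\max(\eps-|s|,0)$, this gives
\begin{equation}\label{renewal}
\sum_M\int_{D\cap T^{-M}D}\Theta(S_Mr-L)\,\Psi\Big(\frac{I_M-m}b\Big)\,d\PP\longrightarrow\frac{\PP(D)^2}{\bar r}\,\EE\Psi(\Xi)\int\Theta(s)\,ds.
\end{equation}
Since $L$ can be shifted by a constant, \eqref{renewal} also holds for finite sums of multiples of translates of this function. Choose such a sum $\Theta$, supported in $(-\infty,-\eps]$, with $0\le\Theta(s)\le e^{\delta s}$ and $\int\Theta\ge1/\delta-C\eps$. Then take $q$ so large that the errors in Lemma \ref{words}(1) are less than $\eps$.

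\medskip\noindent\textit{Closing up.}
For each $x$, boundedly many $M$ contribute to \eqref{renewal}. So we may restrict to $x\in\mathcal E_L$ and $M\le(1+\eps)L/\bar r$, at a cost of $o(1)$. If $x\in D\cap T^{-M}D$, then $W=x_0\dots x_{M-1}$ is closed, $W^\infty\in D$ and $x\in[W]_q$.

The first term in \eqref{split} is the same for $x$ and for $W^\infty$. On $\mathcal E_L$, so is each value of $R$ whose two indices are at distance more than $2q_L$ from each other and from $0$ and $M$. Thus
\[
I_M(x)-I_M(W^\infty)=O(Lq_L)=o(b).
\]
By Lemma \ref{words}(1), the integral of $\Theta(S_Mr-L)$ over $[W]_q$ is at most $e^{C\eps}\PP(D)e^{-\delta L}$, and it vanishes unless $\ell(W)\le L$. Hence
\[
\liminf_{L\to\infty}e^{-\delta L}\sum_W\Psi\Big(\frac{I_M(W^\infty)-m}b\Big)\ge e^{-C\eps}\frac{\PP(D)}{\bar r}\,\EE\Psi(\Xi)\int\Theta,
\]
where $W$ ranges over the closed words with $W^\infty\in D$, $\ell(W)\le L$ and $M\le(1+\eps)L/\bar r$. By Lemma \ref{words}(2), only $O(Le^{\delta L/2})$ of these are not primitive. An unoriented geodesic accounts for $2M$ words in all.

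Sum over finitely many $q$-cylinders of total measure at least $1-\eps$, and let $\eps\to0$. With Lemma \ref{kernel}(1) and \eqref{pgt}, we obtain
\[
\liminf_{L\to\infty}\frac1{\pi(L)}\sum_{\ell(\gamma)\le L}\Psi\Big(\frac{i(\gamma,\gamma)-m}b\Big)\ge\EE\Psi(\Xi).
\]
The same inequality for $1-\Psi$ gives the matching upper bound.
\end{proof}

\section{The proofs of Theorems \ref{T2} and \ref{T3}}\label{S4}

A \emph{rooted word} is a closed word with a distinguished cusp run, the \emph{root}, in its first letter. Adding a full turn to the root of $W$ gives a rooted word $W^+$. A \emph{family} is a maximal sequence $W,W^+,W^{++},\dots$. The root of its first member has winding at most $1$. For primitive $W$, we write $i(W)$ for the self-intersection number of its geodesic.

\begin{lemma}\label{families}
Each family determines one of the oriented orthogeodesics counted by $\Ort$, and each such orthogeodesic comes from exactly two families. If it has length $d$, then the member with root winding $w$ has length
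\[
d+2\log w+O(1/w)\quad\text{if }w\ge1,\qquad d+O(1)\quad\text{if }w\le1.
\]
\end{lemma}

\begin{proof}
Put the pivot of the root at $\infty$, as in the proof of Lemma \ref{tails}. A rooted word then corresponds to a hyperbolic element $\tau$ whose axis has pivot $\infty$, up to conjugation by $\langle\tau_c\rangle$. Adding a turn replaces $\tau$ by $\tau_c^{\pm1}\tau$, where the sign is the direction of the run. So a family determines a non-trivial double coset $\langle\tau_c\rangle\tau\langle\tau_c\rangle$ and a sign.

Conversely, for any $\tau\notin\langle\tau_c\rangle$ and large $|j|$, the element $\tau_c^j\tau$ is hyperbolic and its axis has pivot $\infty$. So each double coset and each sign come from exactly one family.

The double cosets correspond to the oriented orthogeodesics, with $d=2\log|\tau_{21}|$. Here $\tau_{21}$ is the lower left entry, and $|\tau_{21}|\ge1$ because the length one horocycle is embedded. The axis of $\tau$ satisfies $2\sinh(\ell/2)=|\tau_{21}|\,|\xi-\eta|$. The estimates now follow from \eqref{diam}.
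\end{proof}

Fix a large constant $C_0$. A rooted word is \emph{dominant} if it is primitive, its root has winding at least $C_0$, and no cusp run has larger winding.

\begin{lemma}\label{steps}
If $W$ is dominant and has $M$ letters, then $W^+$ is dominant and
\[
1\le i(W^+)-i(W)\le CM.
\]
The difference equals $1$ if the winding of the root of $W$ exceeds that of every other cusp run by at least $C_0$.
\end{lemma}

\begin{proof}
The root of $W^+$ is its only cusp run of largest winding, so $W^+$ is primitive. Near the top of the root excursion, the geodesic of $W^+$ contains a loop that goes once around the cusp and is based at a self-intersection. Removing it gives a curve in the class of $W$ with fewer crossings. This is the lower bound.

Conversely, insert a horocyclic loop at the top of the root excursion of $W$. After a small perturbation, this gives a curve in the class of $W^+$. It has one new crossing on the root excursion, and at most two with each other excursion that reaches this height. There are at most $2M$ such excursions. By \eqref{diam}, there are none under the last hypothesis.
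\end{proof}

In particular, \emph{a family has at most one dominant member with a given self-intersection number}.

\begin{lemma}\label{density}
For $\alpha<2/3$, the variable $Q$ has a bounded, uniformly continuous density $f$, with $\liminf_{y\to\infty}y^{1+\alpha}f(y)>0$. If $\alpha<1/2$, then $f>0$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
View $\Pi_c(\lambda_ct^{-\alpha})$ as the number of points above $t$ in a Poisson process of intensity $\alpha\lambda_cw^{-\alpha-1}dw$. Let $w^*$ be the largest point over all cusps. Let $Q_c$ be $Q$ plus twice the sum of the points of the process of $c$, which is finite as $\alpha<1$. Adding a point $w>w^*$ to this process changes $Q$ into $Q_c+w$. Mecke's formula, applied to the largest point, shows that $Q$ has the density
\[
f(y)=\sum_{\text{cusps}}\alpha\lambda_c\,\EE\Big[(y-Q_c)^{-\alpha-1}\mathbf 1_{y>Q_c+w^*}\Big].
\]
The integrand is at most $(w^*)^{-\alpha-1}$, which is integrable because $(w^*)^{-\alpha}$ is exponentially distributed. The variable $Q_c+w^*$ has no atoms, since it increases strictly with $w^*$ when the other points are fixed. By dominated convergence, $f$ is continuous and vanishes at infinity. Fatou's lemma gives the lower bound on the tail.

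If $\alpha<1/2$, the event $w^*<v$ has positive probability, and on it $Q_c+w^*$ has conditional mean $O(v^{1-2\alpha})$. Letting $v\to0$ shows that $f(y)>0$ for all $y>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Here $b=L^{1/\alpha}$. We count oriented geodesics, which doubles all counts, and we root each of them at a cusp run of largest winding.

\medskip\noindent\textit{Geodesics with small windings.}
Let $Z(L,u)$ be the number of geodesics of length at most $L$ whose cusp windings are all at most $u$. We claim that
\begin{equation}\label{small}
Z(L,u)\le C\pi(L)(u/b)^2\qquad(u\ge1).
\end{equation}
By Lemmas \ref{mixing}(1) and \ref{tails}, there is $s>0$ with $\EE e^{sS_Mr}\le C^M$ for all $M$. So for a small constant $\eps_0>0$, the event $S_{\lfloor\eps_0L\rfloor}r\ge L/3$ has exponentially small probability. By Lemma \ref{words}(2), the geodesics with length at most $L/2$, or with fewer than $\eps_0L$ letters, form an exponentially small proportion.

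Each remaining geodesic gives at least $\eps_0L$ words. Their sets $[W]$ lie in the event that the first $\lfloor\eps_0L\rfloor$ letters have no cusp winding above $u$. By Lemma \ref{mixing}(2), applied to letters at a large fixed distance from each other, this event has probability at most $C\exp(-Lu^{-\alpha}/C)\le C(u/b)^2$. Lemma \ref{words}(2) now gives \eqref{small}.

Consider the geodesics with length at most $L$, exactly $k$ self-intersections and root winding in $[u,2u)$, where $u\ge C_0$. They lie in distinct families. Adding between $1$ and $u$ turns to their roots therefore gives distinct geodesics, all counted by $Z(L+C,3u)$. So there are at most $C\pi(L)u/b^2$ of them. Sum over dyadic $u$, and use \eqref{small} for windings below $C_0$. For fixed $a>0$ and large $L$, we find that at most $Ca\,\pi(L)/b$ geodesics of length at most $L$ have exactly $k$ self-intersections and all cusp windings below $ab$.

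\medskip\noindent\textit{Shifting the self-intersection number.}
Let $0<\eps<a$, and let $j$ be an integer with $CL\le j\le\eps b$. Take a geodesic with length at most $L$, exactly $k$ self-intersections and root winding at least $ab$. By Lemma \ref{steps}, adding at most $j$ turns gives a geodesic with exactly $k+j$ self-intersections. By Lemma \ref{families}, its length is at most $L+3\eps/a$. The new geodesic determines the family, so this map is injective. Therefore
\[
N(L,k)\le N(L+3\eps/a,\,k+j)+Ca\,\pi(L)/b.
\]
Average over $j$ and apply Theorem \ref{T1}. The distribution functions converge uniformly, since the limit is continuous. With $y=(k-m)/b$, we get
\[
\frac{b}{\pi(L)}N(L,k)\le \frac{e^{3\delta\eps/a}}{\eps}\int_y^{y+\eps}f+Ca+o(1),
\]
uniformly in $k$. Starting instead from $(L-3\eps/a,\,k-j)$ gives
\[
\frac{b}{\pi(L)}N(L,k)\ge \frac{e^{-3\delta\eps/a}}{\eps}\int_{y-\eps}^{y}f-Ca-o(1).
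\]
Let $\eps\to0$ and then $a\to0$, and use Lemma \ref{density}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume that $\eps<1$, and we argue along a sequence with $k/K(L)\to\infty$. Then $L^2=o(k)$ and $Lk^{-\alpha}\to0$. Put $a=\eps/20$.

Every family that we consider has a member of length $O(L)$, so its words have $O(L)$ letters. Their total winding around funnels is also $O(L)$, since the two sides of a triangle at a funnel corner are at positive distance. For such a family, let $J$ be the value of $\sum_{\text{cusps}}\int_0^\infty Y_c^2\,du$ when the root is left out. By \eqref{split} and Lemma \ref{kernel}, a primitive member with root winding $w$ satisfies
\begin{equation}\label{onejump}
-CL^2\le i(W)-w\le3J+CL^2.
\end{equation}

Call the family \emph{good} if $J\le ak$, and \emph{bad} otherwise. In a good family, all cusp windings other than that of the root are at most $ak$. By \eqref{onejump} and Lemma \ref{steps}, exactly one primitive member has $k$ self-intersections, and it has $|w-k|\le4ak$. Its root is its only cusp run of largest winding. By Lemma \ref{families}, its length is within $\eps$ of $d+2\log k$. There are $2\Ort(t)$ families with $d\le t$, and each geodesic has two orientations. So it suffices to show that the following two numbers are $o(e^{\delta t})$:
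\begin{itemize}
\item[(i)] the number of bad families with $d\le t$;
\item[(ii)] the number of geodesics counted by $N(L,k)$ that lie in a bad family when rooted at a cusp run of largest winding.
\end{itemize}

\noindent\textit{A probability estimate.}
Let $Y(v)$ be the number of cusp runs with winding greater than $v$ among the first $CL$ letters of $x\in\Sigma$. We claim that, uniformly for $1\le u\le2k$,
\begin{equation}\label{ld}
\PP\Big(\int_0^{2u}Y(v)^2\,dv>ak\Big)=o(1)\,(u/k)^3.
\end{equation}
Let $v_s=2^{-s}u$, for those $s\ge0$ with $v_s\ge1/2$. The integral is at most $CL^2+\sum_sv_sY(v_s)^2$. The sum $L^2\sum_sv_s^{1-2\alpha}$ is at most $CL^2k^{1-2\alpha}$, $CL^2\log(2k)$ or $CL^2$, according to the sign of $\alpha-1/2$. In each case it is $o(k)$. Choose $B\to\infty$ so slowly that $B^2$ times this bound is still $o(k)$. Put
\[
t_s=BLv_s^{-\alpha}+a_1(k/u)^{1/2}2^{s/4},
\]
with $a_1>0$ fixed and so small that $\sum_sv_st_s^2\le ak/2$. The event in \eqref{ld} then forces $Y(v_s)>t_s$ for some $s$.

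By Lemmas \ref{mixing}(1) and \ref{tails}, $\PP(Y(v)\ge j)\le(CLv^{-\alpha})^j/j!$. Hence $\PP(Y(v_s)>t_s)\le(C/B)^{t_s}$. Summing over $s$, and using $t_s\ge a_1(k/u)^{1/2}2^{s/4}$, proves \eqref{ld}.

\medskip\noindent\textit{Counting bad families.}
We count families through their first members, which have length $d+O(1)$. In a bad family, either some cusp winding other than that of the root exceeds $2k$, or the first member has $[W]$ inside the event \eqref{ld} for $u=k$. The first possibility has probability $O(Lk^{-\alpha})=o(1)$. So Lemma \ref{words}(2) gives (i).

A geodesic in (ii) has root winding $w\le2k$ by \eqref{onejump}. It is dominant, since otherwise \eqref{split} would give $k\le CL^2$. Say $u\le w<2u$, with $u$ a power of two. Its family has $d\le L-2\log u+C$, and its first member has $[W]$ inside the event \eqref{ld}. Each family contains at most one such geodesic. By Lemma \ref{words}(2), the number (ii) is at most
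\[
o(1)\sum_{u\le2k}e^{\delta L}u^{-2\delta}(u/k)^3=o(e^{\delta L}k^{-2\delta})=o(e^{\delta t}).\qedhere
\]
\end{proof}

\section{Corollary and remarks}\label{S5}

\begin{proof}[Proof of Corollary \ref{C}]
For (1), choose $\eps$ so that $\Ort$ is constant on $[t-\eps,t+\eps]$ and $\eps e^{\delta t}<1$. Theorem \ref{T3} applies for large $k$, and both counts are integers.

For (2), we have $t\to\infty$, so the claim follows from Theorem \ref{T3} and $\Ort(t)\sim\rho e^{\delta t}$.

For (3), put $b=L^{1/\alpha}$ and note that $\pi(L)/b\sim e^{\delta L}b^{-2\delta}/(2\delta)$. Comparing Theorems \ref{T2} and \ref{T3} at $k=\lfloor yb\rfloor$, with $y$ large and fixed, shows that $f(y)\sim2\delta\rho\,y^{-2\delta}$ as $y\to\infty$. If $k/b\to\infty$, the claim is therefore (2). If $k/b$ stays in a compact subset of $(0,\infty)$, it follows from Theorem \ref{T2}, because $f>0$ there. Every sequence has a subsequence of one of these two kinds.
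\end{proof}

\begin{remark}
All five cases of Theorem \ref{T1} occur among pairs of pants with two cusps. For $s>2$, the group generated by $z\mapsto z+s$ and $z\mapsto z/(sz+1)$ has index two in a Hecke group, and its critical exponent takes every value in $(1/2,1)$ as $s$ varies \cite{PS}. For $s=2$ the surface is the thrice punctured sphere, and Corollary \ref{C} gives
\[
N(L,k)\sim\frac{3}{2\pi^2}\,\frac{e^L}{k^2}\qquad\text{when }k/L^2\to\infty\text{ and }k=o(e^{L/2}).
\]
\end{remark}

\begin{remark}
Both thresholds can be read from \eqref{split}. The mean of $H$ is finite exactly when $\int p_c^2\,du<\infty$ for every cusp, that is, when $\delta>3/4$. The function $h^0$ in \eqref{hzero} is square integrable exactly when $\delta>5/6$. Theorem \ref{T1} does not cover finite area: there $h^0$ grows like $\log w$, as $r^0$ does, and the proof that $\sigma>0$ breaks down. We also do not prove a local version of Theorem \ref{T1} for $\delta\ge5/6$. In that range the largest winding is much smaller than $b(L)$, so varying it alone is not enough.
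\end{remark}

\end{document}
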